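\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\parskip\medskipamount
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\ep}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\hh}{\mathsf h}
\newcommand{\mm}{\mathsf m}
\newcommand{\ee}{\mathsf e}
\newcommand{\ff}{\mathsf f}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\tr}{tr}

\title{Cutoff for the interchange process on every finite tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the interchange process exhibits total variation cutoff along every sequence of finite trees whose size $n$ tends to infinity. Nothing is assumed about the degrees or the shape of the trees, and the cutoff time is the time at which $n$ independent random walks, one from each vertex, mix. As an application, the lazy shuffle on the complete $d$-ary tree has cutoff at $n^2\log(nd)/(d-1)$ steps, for all degrees and heights. For fixed $d$, this is a conjecture of Nestoridi and Nguyen.
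\end{abstract}

\section{Introduction}
A set of transpositions is a minimal generating set of the symmetric group exactly when it is the edge set of a tree. Cutoff for the corresponding card shuffle is known for the star, by representation theory \cite{FOW,Diaconis}, and for the path, by monotonicity \cite{Lacoin}. Both methods depend on the special shape of the tree.

We show that cutoff holds on all trees. Let $\mathcal T$ be a tree whose vertex set $V$ has $n$ elements, and put card $x$ on vertex $x$. In the \emph{interchange process}, each edge rings at rate $1$, and the cards at its ends are then exchanged. Let $\sigma_t(x)$ be the position of card $x$ at time $t$, let $\mu_t$ be the law of $\sigma_t$, and let $d(t)$ be the total variation distance between $\mu_t$ and the uniform measure $U$. One step of the \emph{lazy shuffle} picks a uniform edge and makes the exchange with probability $1/2$.

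Jonasson \cite{Jonasson} bounded the mixing time on trees and found its order in many cases. Nestoridi and Nguyen \cite{NN} diagonalized the random walk on the complete $d$-ary tree. They deduced that the lazy shuffle needs at least $\frac1{d-1}n^2\log n-O(n^2)$ steps, and conjectured cutoff at that time. Cutoff has recently been proved on the cycle by Defant \cite{Defant}, and on paths with inhomogeneous conductances by Tang and Yang \cite{TY}; the preprint \cite{CM} concerns graphs that converge to a compact space. For the exclusion process, which is a projection of the shuffle, Hermon, Kozma and Salez \cite{HKS} prove cutoff when return probabilities are $O(1/n)$ on the scale of the relaxation time. General trees do not satisfy this condition. For a single random walk on a tree, cutoff is rare \cite{GNS}.

Each card performs the random walk with kernel $P_t=e^{-tL}$, where $L$ is the Laplacian of $\mathcal T$. We denote the entries of $P_t$ by $p_t(x,y)$ and the eigenvalues of $L$ by $0<\gamma=\gamma_2\le\dots\le\gamma_n$. Set
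\[
\Phi(z)=\frac{z^2}{|z|+1/n},\qquad \Psi(t)=\sum_{x,y\in V}\Phi\Big(p_t(x,y)-\frac1n\Big),\qquad t_*=\min\{t:\Psi(t)\le1\}.
\]
Our main result is the following.

\begin{theorem}\label{thm:main}
Along any sequence of trees with $n\to\infty$, and for every $\ep\in(0,1)$,
\[
d\big((1-\ep)t_*\big)\to1\qquad\text{and}\qquad d\big((1+\ep)t_*\big)\to0 .
\]
The lazy shuffle exhibits cutoff at $2(n-1)t_*$ steps.
\end{theorem}

Up to absolute constants, $\Psi(t)$ is the sum over $x$ of the squared Hellinger distances from $p_t(x,\cdot)$ to equilibrium. The proof shows that $\Psi((1-\ep)t_*)\to\infty$ and $\Psi((1+\ep)t_*)\to0$. Hence $t_*$ is also the cutoff time of $n$ independent walks, one started at each vertex.

The lower bound uses a distinguishing statistic, in the spirit of Wilson \cite{Wilson}. For the upper bound we root the tree at its centroid, as is done for one walk in \cite{BHP}. If the relaxation time is $n^{o(1)}$, the centroid has degree $n^{1-o(1)}$, and the cards that visit it at nearly the same time are nearly uniformly permuted. Otherwise we reveal the cards in a random order and study the law of one card given the motion of those already revealed. This scheme is used by Defant \cite{Defant} and is related to the chameleon process of Morris \cite{Morris}. We prove a pointwise second moment bound for the conditional law. A second moment alone does not suffice, because the slow parts of a tree can be very small, and they then contribute linearly to $\Psi$. We therefore classify the routes of a card by their passages through the centroid. An inequality of Sa\u{g}lam \cite{Saglam} shows that each class has a small first or second moment.

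In many cases $t_*$ can be read off from the spectrum.

\begin{theorem}\label{thm:examples}
\begin{itemize}
\item[(a)] If the maximum degree is $n^{o(1)}$, then $t_*$ is asymptotic to the solution $t$ of $n\sum_{i\ge2}e^{-2\gamma_it}=1$.
\item[(b)] On complete $d$-ary trees of height $h$, where $d\ge2$ and $h\ge1$ vary in any way with $n\to\infty$, the lazy shuffle exhibits cutoff at $\frac1{d-1}n^2\log(nd)$ steps.
\end{itemize}
\end{theorem}

Thus the time conjectured in \cite{NN} is correct if and only if $h\to\infty$, and in particular for every fixed $d$. For fixed $h$ it must be multiplied by $1+1/h$.

Our results concern the first order of the mixing time only. We leave open the window and the limit profile on general trees, as well as the case of unequal edge rates.

\section{One card and two cards}
This section collects the estimates that are used for all trees. Constants $c,C>0$ do not depend on $n$, and $n$ is large. A quantity is \emph{negligible} if it decays faster than every power of $n$. We write $X\lesssim Y$ if $X\le(\log n)^CY$ up to a negligible additive error.

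Norms and inner products refer to counting measure, and $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm. Inequalities between vectors or matrices, and squares of vectors, are entrywise. We also use $\one_B$ for the projection on the coordinates in $B$. Let $\Pi$ be the matrix with all entries $1/n$, and let $\tilde P_t=P_t-\Pi$, with entries $\tilde p_t(x,y)$.

The function $\Phi$ is convex, it lies between $\frac12\min(|z|,nz^2)$ and $\min(|z|,nz^2)$, and $\Phi(az)\le a^2\Phi(z)$ for $a\ge1$. For a matrix $W$ put $\Phi(W)=\sum_{x,y}\Phi(W(x,y))$. Then
\begin{equation}\label{eq:Phi}
\Phi(W+W')\le2\Phi(W)+2\Phi(W'),\qquad \Phi(YWY')\le\Phi(W)
\end{equation}
whenever $Y,Y'$ are doubly substochastic. In particular $\Psi(t)=\Phi(\tilde P_t)$ is nonincreasing.

\subsection{The walk of one card}
Fix a root $o$ such that every component of $\mathcal T\setminus\{o\}$ has at most $n/2$ vertices, and call these components \emph{branches}. Let $\lambda_B$ be the least eigenvalue of the principal submatrix of $L$ on a branch $B$, and let
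\[
T=\max_B1/\lambda_B,\qquad \beta(t)=\frac1n\sum_B|B|e^{-2\lambda_Bt}.
\]
In sums over branches we count $\{o\}$ as a branch with $\lambda=\infty$. Let $\tau$ be the hitting time of $o$, let $K_t$ be the kernel of the walk killed at $o$, and let $R_t=P_t-K_t$. Put $q_t(x)=\PP_x(\tau>t)$, and let $\bar q_t$ be its average over $x$. The Green function $G=\int_0^\infty K_t\,dt$ is given by the depth of the last common ancestor, and its operator norm is $T$.

Using $\one_B$ as a test function for $\lambda_B$, the ground state of a branch as a test function for $\gamma$, and interlacing, we get
\begin{equation}\label{eq:T}
|B|\le T\le\max_x\E_x\tau\le n^2,\qquad 1\le\gamma T\le\Big(1-\max_B\frac{|B|}n\Big)^{-1}\le2 .
\end{equation}
The spectral theorem and Jensen's inequality give, for $u\le t$,
\begin{equation}\label{eq:q}
\|\one_Bq_t\|_2^2\le|B|e^{-2\lambda_Bt},\qquad \bar q_t\le\beta(t)^{1/2},\qquad \bar q_u\le\bar q_t^{\,u/t},\qquad \beta(u)\le\beta(t)^{u/t}.
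\end{equation}

\begin{lemma}\label{lm:one}
Let $0<r\le CT\log n$ and $u\ge0$.
\begin{itemize}
\item[(a)] We have $|\tilde p_{r+u}|\le2r^{-1/2}e^{-\gamma u}$. In particular, $p_r\le C\sqrt{(\log n)/r}$ and $p_T\le3T^{-1/2}$.
\item[(b)] If $\operatorname{dist}(x,y)\ge\sqrt{1+r}\,\log^2n$, then $p_r(x,y)$ is negligible.
\item[(c)] We have $\int_0^rp_u(o,o)\,du\le2(r+T)/n$. If $u\ge T$, then $0\le\tilde p_u(o,o)\le2\bar q_u/n$.
\item[(d)] If $r\ge T$, then $R_r\lesssim1/n$ and $K_r\lesssim G/T$.
\item[(e)] If $r\ge cT\log n$, then for all branches $B,B'$,
\[
\|\one_B(R_r-\Pi)\one_{B'}\|_\HS^2\lesssim\frac{|B||B'|}{n^2}\big(e^{-2\lambda_Br}+e^{-2\lambda_{B'}r}+\beta(r)\big).
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) We use Nash's argument. The function $f=\tilde p_r(x,\cdot)$ has sum zero. Summing the increments of $f_+^2$ along a path from $x$ to a vertex where $f\le0$ gives $f(x)^2\le2\|f\|_2\langle f,Lf\rangle^{1/2}$. By the spectral theorem, $\|f\|_2^2\le f(x)$ and $\langle f,Lf\rangle\le f(x)/r$. So $\tilde p_r(x,x)\le2r^{-1/2}$, and the spectral theorem and Cauchy--Schwarz give the rest.

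(b) The projection of the walk on the path from $x$ to $y$ is a time change of a reflected simple random walk, and it jumps at rate at most $2$. The usual exponential bound applies.

(c) Start the walk from the uniform law. Its expected time at $o$ during $[0,r+T]$ equals $(r+T)/n$, and is at least $(1-\bar q_T)\int_0^rp_u(o,o)\,du$. Since $p_u(o,o)$ is nonincreasing, we also have $1/n\ge(1-\bar q_u)p_u(o,o)$. Now use $\bar q_T\le1/e$.

(d) Let $f$ be analytic and bounded by a constant on the right half plane. On $[r,2r]$, it differs negligibly from its Taylor polynomial at $3r/2$ of degree $N=\lceil\log^2n\rceil$. By Markov's inequality for derivatives, the maximum modulus of such a polynomial on an interval is at most $CN^2$ times its mean modulus. Hence
\begin{equation}\label{eq:reg}
|f(r)|\lesssim\frac1r\int_r^{2r}|f(u)|\,du .
\end{equation}
This gives the bound on $K_r$. Let $\tau_x,\tau_y$ be independent hitting times of $o$ from $x$ and $y$, and set $p_u=0$ for $u<0$. By the Markov property and symmetry,
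\begin{equation}\label{eq:R}
R_u(x,y)=\E\,p_{u-\tau_x-\tau_y}(o,o).
\end{equation}
So \eqref{eq:reg} and (c) give the bound on $R_r$.

(e) Let $e^{-2\lambda r}$ be the largest of the three terms in the bracket. Since $\beta(r)\ge e^{-2r/T}/n$, we have $\lambda T\le C$. By \eqref{eq:q}, $\int_a^\infty\bar q_u\,du\le T\bar q_a\le Te^{-\lambda a}$ for $a\le r$. Thus \eqref{eq:reg}, \eqref{eq:R} and (c) yield
\[
n\,|R_r(x,y)-1/n|\lesssim\E e^{-\lambda(r-\tau_x-\tau_y)_+}\le e^{-\lambda r}g(x)g(y),
\]
where $g(x)=\E_xe^{\lambda(\tau\wedge r)}=1+\int_0^r\lambda e^{\lambda u}q_u(x)\,du$. By \eqref{eq:q}, $\|\one_Bg\|_2\le(1+\lambda r)|B|^{1/2}$, and the same holds for $B'$.
\end{proof}

\subsection{Correlations and the lower bound}
Part (b) of the next lemma is a case of Liggett's comparison inequality \cite[Chapter VIII]{Liggett}.

\begin{lemma}\label{lm:corr}
\begin{itemize}
\item[(a)] If each $F_x$ is a bounded function of the trajectory of card $x$ on $[0,t]$, then $\Var\sum_xF_x\le2\sum_x\Var F_x$.
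\item[(b)] For $x\ne y$ and every real $f$, we have $\E f(\sigma_t(x))f(\sigma_t(y))\le P_tf(x)P_tf(y)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Each card is a Markov chain in the filtration of the whole process. So the Doob martingale of $F_x$ has finite variation and jumps only when card $x$ moves. At most two of these martingales jump at once. The quadratic variation of their sum is therefore at most twice the sum of their quadratic variations.

(b) With $g=P_{t-r}f$, the process $g(\sigma_r(x))g(\sigma_r(y))$ has drift $-(g(\sigma_r(x))-g(\sigma_r(y)))^2$ when the two cards are adjacent, and no drift otherwise.
\end{proof}

\begin{lemma}\label{lm:lower}
For all $t$, we have $d(t)\ge\Psi(t)/(\Psi(t)+8)$.
\end{lemma}

\begin{proof}
Let $g=\tilde p_t/(|\tilde p_t|+1/n)$ and $F(\sigma)=\sum_xg(x,\sigma(x))$. The means of $F$ under $\mu_t$ and $U$ differ by $\Psi=\Psi(t)$. Both variances are at most $2\Psi$, by Lemma \ref{lm:corr}(a) and its limit at infinite time. Centering $F$ at the midpoint of the two means, Cauchy--Schwarz gives $\Psi^2\le2d(t)(4\Psi+\Psi^2/2)$.
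\end{proof}

\subsection{Exchanging two cards}
Let $H(t)$ be the relative entropy of $\mu_t$ with respect to $U$, and write $\hh(\mu,\nu)=\|\sqrt\mu-\sqrt\nu\|_2$. For $a,b\in V$, let $\mu_t^{ab}$ be the law of $\sigma_t\circ(ab)$ and let $m_t^\pm=(\mu_t\pm\mu_t^{ab})/2$. Define
\[
D_t(a,b)=\sum_\sigma\frac{m_t^-(\sigma)^2}{m_t^+(\sigma)}\le1,\qquad \Delta_t(a)=\frac1n\sum_bD_t(a,b),\qquad \bar\Delta_t=\frac1n\sum_a\Delta_t(a).
\]
Note that $D_t(a,b)\le\hh(\mu_t,\mu_t^{ab})^2\le2D_t(a,b)$. Let $Q_t(\{a,b\},\{a',b'\})$ be the part of the sum $D_t(a,b)$ in which $\sigma\{a,b\}=\{a',b'\}$. This kernel on unordered pairs has row sums $D_t$. It is bounded by the transition kernel of a pair of cards, and it is symmetric because $\mu_t(\sigma)=\mu_t(\sigma^{-1})$.

\begin{lemma}\label{lm:two}
\begin{itemize}
\item[(a)] $D_{r+u}\le Q_rD_u$ and $\Delta_{r+u}\le P_r\Delta_u$.
\item[(b)] $D_t(a,b)\le C(\Delta_t(a)+\Delta_t(b))$.
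\item[(c)] $d(t)^2\le n\bar\Delta_t\le-CT\,H'(t)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) We have $m^\pm_{r+u}(\sigma)=\sum_{\sigma''\sigma'=\sigma}m_u^\pm(\sigma'')m_r^\pm(\sigma')$, where $m_u^\pm$ refers to the pair $\sigma'\{a,b\}$. Cauchy--Schwarz gives the first claim, and averaging over $b$ gives the second.

(b) The Hellinger distance between the laws of $\sigma_t$ and $\sigma_t\circ\pi$ is subadditive in $\pi$. Write $(ab)=(az)(bz)(az)$ and average over $z$.

(c) The interchange process on the complete graph has spectral gap $n$ \cite{DS}. Hence $d(t)^2\le\Var_U\sqrt{n!\mu_t}\le n\bar\Delta_t$. For the second inequality we use paths, as in \cite{DSC}. Write $\hh(ab)=\hh(\mu_t,\mu_t^{ab})$, and let $g(x)$ be the sum of $\hh(e)$ over the edges between $o$ and $x$. The transposition $(ab)$ is a product of edges of the path from $a$ to $b$, each used at most twice. So $\hh(ab)\le2g(a)+2g(b)$. Since $g(o)=0$,
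\[
n\bar\Delta_t\le16\|g\|_2^2\le16T\langle g,Lg\rangle=16T\sum_e\hh(e)^2\le-8T\,H'(t).
\]
The last step uses $(x-y)\log(x/y)\ge4(\sqrt x-\sqrt y)^2$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}
The theorem follows from Lemma \ref{lm:lower} and the next statement.

\begin{proposition}\label{prop:upper}
Suppose that $\Psi(t)=O(1)$ along a sequence of trees and times with $n\to\infty$. Then $t/T\to\infty$, and $d((1+\ep)t)\to0$ for every $\ep>0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Proposition \ref{prop:upper}]
The upper bound is the case $t=t_*$. If $\Psi((1-\ep)t_*)$ were bounded along a subsequence, then $d((1-\ep/2)t_*)$ would tend to $0$ along it. But this distance is at least $1/9$ by Lemma \ref{lm:lower}. So $\Psi((1-\ep)t_*)\to\infty$, and Lemma \ref{lm:lower} gives the lower bound.

The ratio of the $\mathrm{Binomial}(N,1/2)$ mass function to the $\mathrm{Poisson}(N/2)$ mass function is bounded. Hence the law $\nu_N$ of the lazy shuffle after $N$ steps is at most $C\mu_t$, where $t=N/(2n-2)$. If $d(t)\to1$, it follows that $\nu_N$ is asymptotically singular to $U$. If $d(t)\to0$, then $\nu_N$ is within $o(1)$ of a law with bounded density. The lazy shuffle has nonnegative spectrum, and its spectral gap is $\gamma/(2n-2)$ by \cite{CLR}. So $\lceil\ep N\rceil$ more steps multiply the $L^2$ distance of that law by at most $e^{-\ep\gamma t}$, which tends to $0$ for $t\ge t_*$.
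\end{proof}

We now begin the proof of Proposition \ref{prop:upper}. Since $\Psi(2T\log n)\le n^{-2}$, we may assume $t\le2T\log n$. From $K_t(x,y)\le2\Phi(\tilde p_t(x,y))+2/n$ and $|B|\le T$, we get
\begin{equation}\label{eq:mass}
\sum_{x\in V'}q_t(x)\le2\Psi(t)+2T|V'|/n\qquad\text{for every union $V'$ of branches.}
\end{equation}
As $q_t(x)\ge e^{-t}$ for $x\neq o$, this implies $t\ge\log(n/CT)$.

Next let $u=\max(t,T)$ and $X=\|\tilde P_u\|_\HS\ge e^{-\gamma u}$. By Lemma \ref{lm:one}(a),
\[
X^2\le\Psi(u)\big(\max|\tilde p_u|+1/n\big)\le C\big(T^{-1/2}X+1/n\big).
\]
Thus $X^2\le C(1/T+1/n)$, which forces $u\ge cT\log T$ when $T$ is large. The two lower bounds together give $t/T\to\infty$, and
\begin{equation}\label{eq:HS}
t\ge cT\log T,\qquad \|\tilde P_t\|_\HS^2\le C(1/T+1/n).
\end{equation}
By passing to subsequences, we may assume that $T=n^{\delta+o(1)}$ for some $\delta\in[0,2]$. Section \ref{sec:small} treats $\delta=0$. Sections \ref{sec:cond} and \ref{sec:large} treat $\delta>0$.

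\section{Trees with subpolynomial relaxation time}\label{sec:small}
In this section $\delta=0$. By \eqref{eq:mass} and \eqref{eq:q}, $\bar q_u\le n^{-u/t+o(1)}$ for $u\le t$. The entropy of the deck initially decays at least at this rate.

\begin{lemma}\label{lm:entropy}
Uniformly in $u\le t/4$, we have $H(u)\le n^{1-u/t+o(1)}$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:upper} for $\delta=0$, assuming Lemma \ref{lm:entropy}]
Let $u\ge T$ and $r\le2t$. Since $\bar\Delta$ is nonincreasing, Lemma \ref{lm:two}(c) gives $n\bar\Delta_u\le CH(u-T)$. Lemmas \ref{lm:two}(a) and \ref{lm:one}(d) give $P_r\Delta_u(o)\le P_{r+T}\Delta_{u-T}(o)\lesssim\bar\Delta_{u-T}$. As $T=o(t)$ and $\Delta\le1$, we obtain
\begin{equation}\label{eq:root}
P_r\Delta_u(o)\le n^{-u/t+o(1)}\qquad(0\le r\le2t,\ 0\le u\le t/4).
\end{equation}
Fix $k\ge4$ and put $s=t/k$. For $x\in B$ let $\alpha(x)=\min(1,\lambda_Bt/\log n)$. By \eqref{eq:q} and \eqref{eq:mass},
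\[
q_r(x)\le\sqrt T\,n^{-\alpha(x)r/t},\qquad \sum_xn^{-\alpha(x)}\le1+T\tr K_t\le n^{o(1)} .
\]
The process $\Delta_{s-r}(\sigma_r(x))$ is a submartingale. Stopping it at $\tau\wedge s$ and using \eqref{eq:root}, we find
\begin{equation}\label{eq:Delta}
\Delta_s(x)\le n^{o(1)}\,\E_xn^{-(s-\tau)_+/t}\le n^{-\alpha(x)/k+o(1)} .
\end{equation}

Let $N=k+3$. By Lemma \ref{lm:two}, $d(Ns)^2\le\frac2n\langle\one,Q_s^N\one\rangle$. This inner product is a sum over sequences of $N+1$ pairs, and we show that it is $o(n)$. The set $V_0=\{\alpha<1/(2k)\}$ is a union of branches, of size at most $n^{1/(2k)+o(1)}$.

For a sequence that avoids $V_0$, mark an occurrence of a vertex $a$ with the least value of $\alpha$. Sum outwards from the marked pair in both directions, using the symmetry of $Q_s$. By \eqref{eq:Delta} and Lemma \ref{lm:two}(b), every row sum involved is at most $n^{-\alpha(a)/k+o(1)}$. So these sequences contribute at most
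\[
n^{1+o(1)}\sum_{a\notin V_0}n^{-\alpha(a)(1+3/k)}\le n^{1-3/(2k^2)+o(1)} .
\]

The sequences whose $i$-th pair meets $V_0$ contribute at most $\sum_{a\in V_0}\sum_{b\neq a}(Q_s^i\one)(a,b)\,(Q_s^{N-i}\one)(a,b)$. Bound all but the last factor of $Q_s^i$ by the kernel of a pair of cards, and use Lemma \ref{lm:two}(b) and \eqref{eq:root}. This gives
\[
(Q_s^i\one)(a,b)\le Cq_{(i-1)_+s}(a)+Cq_s(b)+n^{-1/k+o(1)},
\]
which is trivial for $i\le1$ because $q_0(a)=1$. Since $\sum_{V_0}q_rq_{r'}=\sum_{V_0}q_{r+r'}$, the contribution is at most
\[
Cn\sum_{a\in V_0}q_{t+s}(a)+|V_0|\,n^{1-1/k+o(1)}\le Cne^{-s/T}+o(n)=o(n),
\]
by \eqref{eq:mass}. Hence $d((1+3/k)t)\to0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:entropy}]
Let $\tau_1,\tau_2$ be independent hitting times of $o$ from the uniform law, and put $\theta=\PP(\tau_1+\tau_2>u)$. Splitting $[0,u]$ into $\lceil\log n\rceil$ pieces shows that $\theta\le n^{-u/t+o(1)}$. Set $E=n\theta+n^{3/4}(1+u^2)$. We couple $\sigma_u$ with a uniform permutation so that they disagree at $O(E)$ cards on average. At most $n^{2l}$ permutations disagree with a given one at $l$ cards, so this implies $H(u)\le CE\log n$, as required.

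Divide $[0,u]$ into $N=\lceil n^{1/4}\rceil$ equal windows. Let $C_i$ consist of $o$ and those neighbors $z$ for which, in window $i$, the edge $oz$ rings exactly once and no other edge at $z$ rings. Call all other rings of edges at $o$ irregular. Their expected total number is at most $N\sum_z\deg(z)(u/N)^2\le2nu^2/N$. Let $\xi_i$ be the permutation produced in window $i$ by the edges not at $o$. It fixes $C_i$ pointwise. Let $\mathcal G$ be generated by all the $C_i$ and $\xi_i$.

If the irregular rings are deleted, window $i$ produces $\xi_i$ times a cyclic permutation of $C_i$. Given $\mathcal G$, these cycles are independent and uniform. A uniform permutation $\pi_i$ of $C_i$ has $O(\log n)$ cycles on average. Merging them at random produces a uniform cyclic permutation and changes $O(\log n)$ values on average. So we can couple the true process with
\[
\sigma'=\xi_N\pi_N\cdots\xi_1\pi_1
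\]
so that, apart from $O(E)$ cards on average, each card takes part in no irregular ring and has the same position in both processes after every window.

In the new process, say that a card is active in window $i$ if it starts that window in $C_i$. Let $X_i$ be the set of cards first active in window $i$, and let $Y_i$ be the set of final positions of the cards last active in window $i$. The index $i=\infty$ stands for cards that are never active. These sets are $\mathcal G$-measurable. The \emph{table} of a permutation $\sigma$ is the array $(|\sigma(X_i)\cap Y_{i'}|)_{i,i'}$. The table of $\sigma'$ is within expected $\ell^1$ distance $O(E)$ of the array $Z$ that counts the cards of the true process by the first and last windows in which they visit $o$. By Lemma \ref{lm:corr}(a), $\E\|Z-\E Z\|_1\le(N+1)\sqrt{2n}$.

Let $\tau,\tau'$ be the hitting times of $o$ by the stationary walk on $[0,u]$ and by its time reversal. By the Markov property and reversibility, on $\{a+b\le u\}$ the law of $(\tau,\tau')$ has density $np_{u-a-b}(o,o)\ge1$ with respect to the law of $(\tau_1,\tau_2)$. Therefore $\E Z/n$ is within $\ell^1$ distance $2\theta$ of a product measure. It follows that the table of $\sigma'$ is within expected distance $O(E)$ of $(|X_i||Y_{i'}|/n)$. The same holds for the table of an independent uniform permutation, whose entries are hypergeometric.

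Finally, reshuffle uniformly the cards of $X_\infty$ in $\sigma'$. There are $O(E)$ of them on average, and the table does not change. Given $\mathcal G$, the law of $\sigma'$ is now invariant under permutations of each $X_i$ and of each $Y_i$, since these are absorbed by $\pi_i$. So $\sigma'$ is uniform given its table, as is a uniform permutation. Two tables at distance $l$ are realized by permutations that disagree at no more than $l$ cards. Multiplying both by the same uniform permutations of the sets $X_i$ and $Y_i$ completes the coupling.
\end{proof}

\section{The conditional law of a card}\label{sec:cond}
Put $\rho=(\log n)^{-3}$ and $\kappa=(\log n)^{12}$. Fix $j\ge\rho n$, let $\eta_0$ be a uniform set of $j$ cards, independent of the process, and let $\eta_r=\sigma_r(\eta_0)$. We observe the positions of the cards outside $\eta_0$ at the multiples of $\kappa$. Let $\F_r$ be generated by $\eta_0$ and the observations up to time $r$.

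For multiples $r\le r'$ of $\kappa$ and $x\in\eta_r$, let $A_{r,r'}(x,y)$ be the probability, given $\F_{r'}$, that the card at $x$ at time $r$ is at $y$ at time $r'$. The other rows are zero. This matrix is doubly stochastic on $\eta_r\times\eta_{r'}$. The increments of $\sigma$ between observation times remain independent given the observations, so $A_{r,r'}A_{r',r''}=A_{r,r''}$. Let $J_{r,r'}$ equal $1/j$ on $\eta_r\times\eta_{r'}$ and $0$ elsewhere. The matrices $M_{r,r'}=A_{r,r'}-J_{r,r'}$ multiply in the same way.

In an expression $vA_{r,r'}$, the row vector $v$ is always $\F_r$-measurable, supported on $\eta_r$, and bounded by a constant. Jensen's inequality and Lemma \ref{lm:corr}(a) give, for deterministic $f$,
\begin{equation}\label{eq:V}
\E\big[\langle vA_{r,r+u},f\rangle^2\mid\F_r\big]\le\langle v,P_uf\rangle^2+2\langle v^2,P_uf^2\rangle .
\end{equation}

\subsection{Reduction to a dense set of hidden cards}

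\begin{lemma}\label{lm:reduce}
If $\E\,\Phi(M_{0,t'})\le n^{-c}$ for all $j\ge\rho n$, then $d(t'+T)\to0$.
\end{lemma}

\begin{proof}
Order the cards uniformly at random as $x_1,\dots,x_n$. Let $\mu_r^{(j)}$ be obtained from $\mu_r$ by uniformly permuting the cards $x_1,\dots,x_j$, and let $H_j(r)$ be the expected relative entropy of $\mu_r^{(j-1)}$ with respect to $\mu_r^{(j)}$. Then $H=\sum_{j\ge2}H_j$. We use the fact that relative entropy is at most $C\hh^2\log n$ when the density is at most $n$.

The term $H_j(t')$ is the expected relative entropy of the position of $x_j$, given the positions of $x_{j+1},\dots,x_n$, with respect to the uniform law on the free vertices. It can only increase if we condition on $\F_{t'}$, with $\eta_0=\{x_1,\dots,x_j\}$. Hence $H_j(t')\le Cj^{-1}\log n\;\E\,\Phi(M_{0,t'})$, and $\sum_{j\ge\rho n}H_j(t')=o(1)$. This sum is the expected relative entropy of the positions of a random set of cards, so it is nonincreasing in time.

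For the other terms, note that $\mu_r^{(j)}=\frac1j\sum_{i\le j}(\mu_r^{x_ix_j})^{(j-1)}$. Convexity of $\hh^2$ gives $H_j(r)\le C\bar\Delta_r\log n$. By Lemma \ref{lm:two}(c), for $r\ge t'$,
\[
H(r)\le-C\rho T\log n\;H'(r)+o(1).
\]
Thus $H(t'+T)\le e^{-c\log^2n}\log n!+o(1)$, and Pinsker's inequality applies.
\end{proof}

\subsection{A pointwise second moment bound}
In the next lemma, $\E$ may be the full expectation or the expectation given $\F_{r_0}$ for some $r_0\le r$. In the second case the bound holds outside an $\F_{r_0}$-measurable event of negligible probability. All our quantities are polynomially bounded, so we ignore such events afterwards.

\begin{lemma}\label{lm:key}
If $s\le CT\log n$ is a multiple of $\kappa$, then for every $y$,
\[
\E\,(vA_{r,r+s})(y)^2\lesssim\max_{0\le u\le s}\ (1+u)^{-1/2}\,P_u\big[\E(P_{s-u}v)^2\big](y).
\]
\end{lemma}

We first treat a single window.

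\begin{lemma}\label{lm:window}
There is a family of \emph{good} sets, which contains a uniform $j$-set with probability at least $1-e^{-c\log^3n}$, such that whenever $\eta_r$ is good,
\[
\E\big[(vA_{r,r+\kappa})^2\mid\F_r\big]\le\Big(1-\frac\rho4\Big)P_\kappa v^2+P_{\kappa/2}\big[(P_{\kappa/2}v)^2\big]+Ce^{-\kappa}.
\]
\end{lemma}

\begin{proof}
Let $\xi$ be the permutation produced in the window. Fix $y$, and put $\eta=\eta_r$ and $Z=\xi^{-1}(y)$. Then $(vA_{r,r+\kappa})(y)$ is the conditional expectation of $v(Z)$ given $\xi|_{\eta^c}$.

Generate $\xi$ by clocks of rate $2$ with a fair coin at each ring, and assign to each vertex one of its edges. Follow the card at $y$ backwards in time. Let $u^*$ be the first backward time at which the edge assigned to its current position rings. The event $\Omega=\{u^*\le\kappa/2\}$ has probability $1-e^{-\kappa}$. On $\Omega$, flipping the coin of this ring is a measure preserving involution. It replaces $Z$ by another vertex $Z'$, and $\xi$ by $\xi\circ(ZZ')$. If $Z,Z'\in\eta$, it does not change $\xi|_{\eta^c}$. This bounds the conditional variance of $v(Z)$ from below, and gives
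\begin{equation}\label{eq:flip}
\E\,(vA_{r,r+\kappa})(y)^2\le P_\kappa v^2(y)-\frac14\sum_{a,b\in\eta}w(a,b)\,(v(a)-v(b))^2,
\end{equation}
where $w(a,b)=\PP(\Omega,Z=a,Z'=b)$ is symmetric and does not depend on $\eta$. Put $w(a)=\sum_bw(a,b)$.

Condition on $u^*$ and on the edge $zz'$ that rings, and let $g=p_{\kappa-u^*}(z,\cdot)+p_{\kappa-u^*}(z',\cdot)$. Then $\PP(Z=a)=g(a)/2$. Reversibility and Lemma \ref{lm:corr}(b), applied to $\one_{\{z,z'\}}$, give $\PP(Z=a,Z'=b)\le g(a)g(b)/2$. So $w(a,b)\le C\kappa^{-1/2}w(a)$ by Lemma \ref{lm:one}(a). Call $\eta$ good if $\sum_{b\in\eta}w(a,b)\ge\rho w(a)/2$ for all $y$ and $a$. By the Chernoff bound for sampling without replacement, this fails with probability at most $n^2e^{-c\rho\sqrt\kappa}$.

For good $\eta$, the sum in \eqref{eq:flip} is at least $\rho P_\kappa v^2(y)-Ce^{-\kappa}-2\E[v(Z)v(Z');\Omega]$. Let $Y$ be the backward path. Just after the ring, $Y_{u^*}$ is uniform on $\{z,z'\}$. Hence Lemma \ref{lm:corr}(b) and optional stopping give
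\[
\E[v(Z)v(Z');\Omega]\le\E\big[P_{\kappa-u^*}v(Y_{u^*})^2;\Omega\big]\le P_{\kappa/2}\big[(P_{\kappa/2}v)^2\big](y).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:key}]
Every $\eta_{r'}$ is uniform. By Markov's inequality, outside a negligible event, the conditional probability given $\F_{r_0}$ that some observed set in $[r,r+s]$ is not good is negligible. We omit the resulting errors.

Write $v_u=vA_{r,r+u}$, and define
\[
\varphi(u)=P_u\big[\E v_{s-u}^2\big](y),\qquad \psi(u)=P_u\big[\E(P_{s-u}v)^2\big](y),
\]
the first for multiples of $\kappa$ only. Both are nondecreasing by Jensen's inequality. They agree at $u=s$, and we extend them as constants beyond $s$. By \eqref{eq:V},
\[
\E(P_av_b)^2\le\E(P_{a+h}v_{b-h})^2+2(\max p_a)\,P_{a+h}\big[\E v_{b-h}^2\big].
\]
Apply Lemma \ref{lm:window} to the window that ends at $r+s-u$. Then apply the last display repeatedly, starting from $a=\kappa/2$ and $b=s-u-\kappa$, with $h=\kappa,2\kappa,4\kappa,\dots$, and shorten the last step so as to end at $b=0$. With Lemma \ref{lm:one}(a), this gives for $u<s$
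\[
\varphi(u)\le\Big(1-\frac\rho4\Big)\varphi(u+\kappa)+\psi(u+\kappa)+C\sqrt{\frac{\log n}\kappa}\sum_{0\le l\le C\log n}2^{-l/2}\varphi(u+2^{l+1}\kappa).
\]
Let $u_0=4\kappa/\rho$, and let $\varphi^*$ and $\psi^*$ be the maxima of $\varphi(u)/\sqrt{u+u_0}$ and $\psi(u)/\sqrt{u+u_0}$. Dividing by $\sqrt{u+u_0}$, we get
\[
\varphi^*\le\Big[\Big(1-\frac\rho4\Big)\Big(1+\frac\rho8\Big)+C\kappa^{-1/2}\log^{3/2}n\Big]\varphi^*+2\psi^* .
\]
The bracket is at most $1-\rho/16$. Therefore $\varphi(0)\le32\rho^{-1}\sqrt{u_0}\,\psi^*$.
\end{proof}

\section{Trees with polynomial relaxation time}\label{sec:large}
In this section $\delta>0$, so $t$ is of order $T\log n$ by \eqref{eq:HS}. Fix $\ep\le1/10$ and then a large integer $k$. Let $s$ be the least multiple of $\kappa$ with $ks\ge(1+5\ep)t$. Put $s'=(1-\ep)s$, so that $ks'\ge(1+3\ep)t$. Write $A_i,J_i,M_i$ for the matrices of the interval $[(i-1)s,is]$. By Lemma \ref{lm:reduce}, Proposition \ref{prop:upper} follows once we prove, uniformly in $j\ge\rho n$, that
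\begin{equation}\label{eq:goal}
\E\,\Phi(M_1\cdots M_k)\le n^{-c}.
\end{equation}
Separating $u\le\ep s$ from $u>\ep s$ in Lemma \ref{lm:key} gives
\begin{equation}\label{eq:coarse}
\E(vA_i)^2\lesssim P_{\ep s}\big[\E(P_{s'}v)^2\big]+T^{-1/2}P_s\big[\E v^2\big].
\end{equation}

\subsection{The case $\delta\ge1$}
Let $e_i=\E\|M_{0,is}\|_\HS^2$. The rows of $M_{0,is}$ sum to zero, so \eqref{eq:coarse} gives
\[
e_{i+1}\lesssim\E\|M_{0,is}\tilde P_{s'}\|_\HS^2+T^{-1/2}e_i .
\]
In particular $e_1\lesssim nT^{-1/2}$, by Lemma \ref{lm:one}(a). For large $k$ we have $T^{-1/2}\le e^{-2\gamma s}$, and hence $e_i\lesssim nT^{-1/2}e^{-2\gamma(i-1)s'}$. Next, \eqref{eq:V} and Lemma \ref{lm:one}(a) give
\[
\E\|M_{0,(i+1)s}\tilde P_{s'+u}\|_\HS^2\le\E\|M_{0,is}\tilde P_{s'+u+s}\|_\HS^2+CT^{-1/2}e^{-2\gamma u}e_i .
\]
Apply this for $i=k-2,\dots,1$, and use that $M_1$ is a contraction. We obtain
\[
e_k\lesssim\|\tilde P_{(k-2)s}\|_\HS^2+\frac nTe^{-2\gamma(k-3)s'}\le n^{o(1)}e^{-2\gamma\ep t}\|\tilde P_t\|_\HS^2 .
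\]
By \eqref{eq:HS}, $ne_k\le n^{-c}$, which proves \eqref{eq:goal}.

\subsection{The case $0<\delta<1$: staying in a branch}
For the rest of the section $0<\delta<1$, so all branches are polynomially smaller than the tree. Define
\[
\hat K_r=\frac{K_rG}T=\frac1T\int_r^\infty K_u\,du,\qquad t_1=(1+2\ep)t .
\]
The matrix $\hat K_r$ is nonincreasing in $r$, and $\|\hat K_r\one\|_2^2\le n\beta(r)$.

\begin{lemma}\label{lm:decay}
We have $\max_x\E_x\tau\le t$. There is $c_0\in(0,1)$, independent of $k$, such that $\beta(t_1)\le n^{-1-c_0}$ and $\Phi(\hat K_{t_1})\le n^{-c_0}$.
\end{lemma}

\begin{proof}
By interlacing, $\tr K_{2t}\le e^{-2t/T}+\|\tilde P_t\|_\HS^2$. By \eqref{eq:T}, $\gamma T=1+O(T/n)$, so $e^{-2t/T}\le2e^{-2\gamma t}$. Thus \eqref{eq:HS} gives $n\beta(t)\le T\tr K_{2t}\le C$, and the bound on $\beta(t_1)$ follows. Moreover $n\|R_t-\Pi\|_\HS^2\lesssim1$ by Lemma \ref{lm:one}(e). Since $K_t=\tilde P_t-(R_t-\Pi)$, \eqref{eq:Phi} gives
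\begin{equation}\label{eq:PhiK}
\Phi(K_u)\lesssim1\qquad(u\ge t).
\end{equation}

Let $X$ be a sum of independent variables, each a mixture of exponential laws with means at most $T$. We claim that for convex nondecreasing $\phi$ of linear growth,
\begin{equation}\label{eq:cov}
\Cov(X,\phi(X))\le2T\,\E[X\phi'(X)] .
\end{equation}
For one exponential variable, integration by parts and convexity give $\E[X(\phi(X)-\phi(0))]\le2T\,\E[X\phi'(X)]$. This inequality passes to mixtures, and its left side bounds the covariance. For a sum, apply it to each summand given the others.

The passage time from a vertex $z$ to its parent is such a mixture, since its density is the diagonal entry at $z$ of the kernel killed at the parent. So \eqref{eq:cov} applies to $\tau$, and $\Var_x\tau\le2T\,\E_x\tau$. Suppose that $\E_x\tau\ge(1+\ep/2)t/2$ for some $x\in B$. Then Chebyshev's inequality and Lemma \ref{lm:one}(a) give
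\[
1/2\le q_{t/2+T}(x)\le CT^{-1/4}\|\one_Bq_{t/2}\|_2,\qquad\text{so}\qquad\sum_{y\in B}q_t(y)\ge c\sqrt T .
\]
On the other hand, Jensen's inequality on $B\times B$ and \eqref{eq:PhiK} give $\sum_Bq_t\lesssim1+T/\sqrt n$. This is a contradiction, because $0<\delta<1$. Hence $2\max_x\E_x\tau\le(1+\ep/2)t$.

Now let $x,y$ lie in one branch, with last common ancestor $z$. The function $u\mapsto K_u(x,y)$ is the convolution of $u\mapsto K_u(z,z)$ with the laws of the passage times from $x$ and from $y$ to $z$. So $K_u(x,y)/G(x,y)$ is the density of a variable $X$ as in \eqref{eq:cov}, with $\E X\le(1+\ep/2)t+T$. Taking $\phi(X)=(X-r)_+$ yields
\[
(r-\E X-2T)\,\E(X-r)_+\le2Tr\,\PP(X>r).
\]
For $r\ge r_1:=(1+\ep)t$, this says that $\int_r^\infty\hat K_u\,du\le(8T/\ep)\hat K_r$. The integral therefore decays at rate at least $\ep/(8T)$, and
\[
\hat K_{t_1}\le\frac1T\int_{t_1-T}^\infty\hat K_u\,du\le n^{-c}\hat K_{r_1}.
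\]
It follows that $\hat K_{t_1}\le2n^{-c}\,T^{-1}\int_{r_1}^{t_1}K_u\,du$. Convexity and \eqref{eq:PhiK} finish the proof.
\end{proof}

Let $S_i(x,y)=A_i(x,y)$ if $x,y\neq o$ lie in the same branch, and let $S_i(x,y)=0$ otherwise. A \emph{run} of length $i\ge0$ is a product $S=S_{l+1}\cdots S_{l+i}$. From now on, $\F$ denotes the $\sigma$-field at the start of the product under consideration.

\begin{lemma}\label{lm:run}
There is an integer $m$, depending only on $\delta$, such that $T^{-m/2}\le n^{-10}$ and every run $S$ of length $i>m$ satisfies
\[
\E\big[S(x,y)^2\mid\F\big]^{1/2}\lesssim\hat K_{(i-m)s'}(x,y)+n^{-10}.
\]
\end{lemma}

\begin{proof}
A \emph{potential} on a branch $B$ is a function $w=G\nu$, where $\nu\ge0$ is supported on $B$. Then $K_uw$ is a potential and is nonincreasing in $u$. Put $\bar w=\max(w,\|\nu\|_1)$, which equals $w$ on $B$. For $u\le CT\log n$, we claim that
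\begin{equation}\label{eq:harnack}
P_u\bar w\le C\bar w,\qquad P_u[\bar w^2]\lesssim\sqrt{1+u}\;\bar w^2 .
\end{equation}
Indeed $Lw=\nu-\|\nu\|_1\one_{\{o\}}$, so $P_uw(o)\le\|\nu\|_1\int_0^up_a(o,o)\,da\le\|\nu\|_1$ by Lemma \ref{lm:one}(c). The Markov property at $\tau$ gives $P_uw\le K_uw+\|\nu\|_1$, and hence the first bound. The function $G(z,\cdot)$ changes by at most $1$ along an edge, so $\bar w(y')\le(1+\operatorname{dist}(y,y'))\bar w(y)$. With Lemma \ref{lm:one}(b), this gives the second bound.

We may assume that the run starts at time $0$, and we condition on $\F_0$. Fix $x\in\eta_0$ in a branch $B$. Put $v_r=A_{0,r}(x,\cdot)$ and $\bar G=\max(G,1)$. Lemmas \ref{lm:key} and \ref{lm:one}(a) give $\E v_r^2\lesssim(1+r)^{-1/2}p_r(x,\cdot)$. Let $f=\bar G(\cdot,z)$, and apply \eqref{eq:V} between the successive times $r_l=0,\kappa,2\kappa,4\kappa,\dots,r$. By \eqref{eq:harnack},
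\[
\E\langle v_r,f\rangle^2\lesssim f(x)^2+\sum_l(1+r_l)^{-1/2}P_{r_{l+1}}[f^2](x)\lesssim f(x)^2 .
\]
For $u\le\ep s$, Lemma \ref{lm:one}(d) gives $P_{s-u}\lesssim\bar G/T$. Hence $\E(P_{s-u}v_r)^2\lesssim\bar w_0^2$, where $w_0=G(x,\cdot)/T$. Lemma \ref{lm:key} and \eqref{eq:harnack} now give $\E v_{r+s}^2\lesssim\bar w_0^2+T^{-1/2}P_s[\E v_r^2]$. Choose $m_1$, depending only on $\delta$, with $(T^{-1/4}+T/n)^{m_1}\le n^{-10}$. After $m_1$ iterations, again by \eqref{eq:harnack},
\[
\E v_{m_1s}^2\lesssim\bar w_0^2+n^{-20}.
\]

Let $\zeta_i(y)=\E[(S_1\cdots S_i)(x,y)^2]^{1/2}$, which vanishes outside $B$. We have shown that $\zeta_{m_1}\lesssim w_0+n^{-10}$. By Lemma \ref{lm:key}, Minkowski's inequality and Lemma \ref{lm:one}(d), $\zeta_{i+1}\lesssim\mathsf F\zeta_i+\mathsf N\zeta_i$, where
\[
\mathsf F\zeta=\one_B\max_{u\le\ep s}\frac{\big(P_u[(K_{s-u}\zeta)^2]\big)^{1/2}}{(1+u)^{1/4}},\qquad
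\mathsf N\zeta=\one_B\Big(\frac{(P_s\zeta^2)^{1/2}}{T^{1/4}}+\frac{\|\zeta\|_1}n\Big).
\]
Both maps are monotone and sublinear on nonnegative functions on $B$. For a potential $w=G\nu$ we have $\|w\|_1\le t\|\nu\|_1$ by Lemma \ref{lm:decay}, so \eqref{eq:harnack} gives $\mathsf Fw\lesssim K_{s'}w$ and $\mathsf Nw\lesssim w$. Also, $\mathsf F$ does not increase the maximum norm, and $\mathsf N$ multiplies it by at most $T^{-1/4}+T/n$. Expand $(\mathsf F+\mathsf N)^{i-m_1}w_0$, noting that $w_0\le1$. A term with at most $m_1$ factors $\mathsf N$ is $\lesssim K_{(i-2m_1)s'}w_0$, and every other term is at most $n^{-10}$. So $m=2m_1$ works.
\end{proof}

Call a run \emph{long} if its length $i$ exceeds $m$, and call $r=(i-m)s'$ its \emph{duration}. By Minkowski's inequality, a long run satisfies
\begin{equation}\label{eq:run}
\E\big[\langle vS,f\rangle^2\mid\F\big]\lesssim\langle v,\hat K_rf\rangle^2\qquad(v,f\ge0).
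\end{equation}
Here and below we suppress the term $n^{-10}$ in the entries of $\hat K_r$. It is smaller than every bound that we use for the sums and norms of this matrix, even after summation over all entries.

\subsection{The case $0<\delta<1$: changing branch}
A \emph{crossing} is a matrix
\[
X_i=(A_i-S_i+J_i)(A_{i+1}+J_{i+1})\ \ge\ |(M_i-S_i)M_{i+1}| .
\]
Put $\omega=n^{-(1+c_0)/k}$. By Lemma \ref{lm:decay} and \eqref{eq:q}, $\beta(is')\le\omega^i$ for $i\le k$. We take $k$ so large that $T^{-1/2}\le\omega$. For a random matrix $W$, define
\[
\mm(W)=\E\|W\one\|_2^2,\qquad \ee(W)=n\,\E\|W\|_\HS^2,\qquad \ff(W)=n^2\max_y\E\sum_xW(x,y)^2 .
\]
Note that $\E\,\Phi(W)\le\ee(W)\le\ff(W)$.

\begin{lemma}\label{lm:cross}
Let $v,f\ge0$, with $f$ deterministic.
\begin{itemize}
\item[(a)] If $Y$ is a product of consecutive runs and crossings, with at least one crossing, then $\E[Y\mid\F]\lesssim1/n$ and
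\[
\E\big[\langle vY,f\rangle^2\mid\F\big]\lesssim n^{-2}\|v\|_1^2\|f\|_1^2+n^{-1}\|v\|_2^2\|f\|_2^2 .
\]
\item[(b)] $\E[(vX_i)^2\mid\F]\lesssim n^{-2}\|v\|_1^2+n^{-1}T^{-1/2}\|v\|_2^2$.
\item[(c)] Let $W$ be bounded and $\F_{ls}$-measurable, with rows that are supported on $\eta_{ls}$ and sum to zero. Then $\ee(WM_{l+1}\cdots M_{l+i})\lesssim\omega^i\,\ff(W)$ for $l+i\le k$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Expand $Y$ into products of matrices $S_l$, $A_l-S_l$, $A_l$ and $J_l$. A product that contains some $J_l$ has entries at most $1/j\lesssim1/n$. Any other product contains a factor $A_l-S_l$. Its entry at $(x,y)$ is the conditional probability of an event about the card starting at $x$, on which this card visits $o$ during step $l$ and ends at $y$. That event has probability $\lesssim1/n$ by Lemma \ref{lm:one}(d). The second moment bound follows from Jensen's inequality and Lemma \ref{lm:corr}(a).

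(b) The proof of (a) applies to $Y=A_i-S_i+J_i$ as well. Use \eqref{eq:coarse} for the vector $vY$, and apply (a) with $f=p_{s'}(\cdot,z)$ and with $f=\one_{\{z\}}$. The remaining term satisfies $vYJ_{i+1}\lesssim\|v\|_1/n$.

(c) Put $\varrho_B=e^{-2\lambda_Bs'}+\omega$, so that $\frac1n\sum_B|B|\varrho_B^i\le C\omega^i$ for $i\le k$. Let $e_B$ and $e_B'$ be the values of $\E\|\cdot\one_B\|_\HS^2$ before and after one multiplication by a matrix $M_l$. A row $v$ with sum zero satisfies $vM_l=vA_l$ and $P_{s'}v=K_{s'}v+(R_{s'}-\Pi)v$. By Lemma \ref{lm:one}(e) and Cauchy--Schwarz,
\[
\|\one_BP_{s'}v\|_2^2\lesssim\varrho_B\|\one_Bv\|_2^2+\frac{|B|}n\sum_{B'}(\varrho_B+\varrho_{B'})\|\one_{B'}v\|_2^2 .
\]
By Lemma \ref{lm:one}(d), $\sum_BP_ug\lesssim\sum_Bg+\frac{|B|}n\sum_Vg$ for $g\ge0$ and $u\in\{\ep s,s\}$. So \eqref{eq:coarse} gives
\[
e'_B\lesssim\varrho_Be_B+\frac{|B|}n\sum_{B'}(\varrho_B+\varrho_{B'})e_{B'} .
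\]
By induction, $e_B\lesssim n^{-2}\ff(W)|B|\varrho_B^i$ after $i$ multiplications. Sum over $B$.
\end{proof}

We also need a theorem of Sa\u{g}lam \cite{Saglam}. If $S$ is a symmetric matrix with nonnegative entries, $f,g$ are nonnegative unit vectors, and $a\le b$ are positive integers of equal parity, then $\langle f,S^ag\rangle^b\le\langle f,S^bg\rangle^a$. Applying this to the matrices $K_u$ and using continuity, we get
\begin{equation}\label{eq:saglam}
\langle f,K_{\alpha r}g\rangle\le(\|f\|_2\|g\|_2)^{1-\alpha}\langle f,K_rg\rangle^\alpha\qquad(f,g\ge0,\ 0\le\alpha\le1).
\end{equation}

\begin{proof}[Proof of \eqref{eq:goal} for $0<\delta<1$]
Expand $M_1\cdots M_k$ from left to right. At a factor $M_i$, either choose $S_i$ and move on to $M_{i+1}$, or choose $(M_i-S_i)M_{i+1}$ and move on to $M_{i+2}$. Stop when the second choice has been made $m$ times, or when fewer than two factors remain. There are at most $2^k$ terms, so by \eqref{eq:Phi} we may treat them separately. We bound each factor of the second kind by its crossing.

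\emph{Terms with $m$ crossings.} For a run $S$ of length $i$ put $b(S)=\omega^{(i-m)_+}$. Let $W\ge0$ be an initial segment of the product, and let $X$ be a crossing. By \eqref{eq:run}, Lemma \ref{lm:cross}(a),(b) and Minkowski's inequality,
\begin{align*}
\mm(S)&\lesssim n\,b(S),&\mm(WXS)&\lesssim b(S)\,\mm(W),\\
\ff(WX)&\lesssim\mm(W)+T^{-1/2}\ee(W),&\ee(WS)&\lesssim b(S)\,\ff(W).
\end{align*}
For runs that are not long, we only use that they are doubly substochastic. The first run has $\ee\le n^2$. Hence the segment that ends with the $m$-th crossing has $\ff\lesssim n\prod b(S)+n^2T^{-m/2}$, where the product is over its $m$ runs. The corresponding signed matrix has rows with sum zero, so Lemma \ref{lm:cross}(c) applies to the remaining factors. For large $k$, the whole term therefore has
\[
\ee\lesssim n\,\omega^{k-m^2-2m}\le n^{-c_0/2}.
\]

\emph{Terms with fewer crossings.} By \eqref{eq:Phi}, at the cost of a constant, we may delete everything before the first long run and after the last one. What is left is
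\[
W=S^{(1)}Y_1S^{(2)}\cdots Y_{\ell-1}S^{(\ell)},
\]
where the $S^{(h)}$ are long runs, with durations $r_h$, and the $Y_h$ are as in Lemma \ref{lm:cross}(a). For large $k$ we have $\sum_h(r_h-T)\ge(k-m^2-3m)s'\ge t_1$. Choose $\alpha_h\ge0$ with $\sum_h\alpha_h=1$ and $r_h\ge\alpha_ht_1+T$. If $\ell=1$, then Lemmas \ref{lm:run} and \ref{lm:decay} give $\E\,\Phi(W)\lesssim n^{-c_0}$.

Suppose that $\ell\ge2$. Let $\hat q=\hat K_{t_1}\one$ and $\Gamma=\{x:\hat q(x)\ge T/n\}$. Each row of $\hat K_{t_1}$ has at most $T$ nonzero entries. So Jensen's inequality and Lemma \ref{lm:decay} give $\sum_x\min(\hat q,n\hat q^2/T)\le2n^{-c_0}$. Consequently,
\begin{equation}\label{eq:Gamma}
\sum_\Gamma\hat q\le2n^{-c_0},\qquad|\Gamma|\le\frac{2n^{1-c_0}}T,\qquad\sum_{\Gamma^c}\hat q^2\le2Tn^{-1-c_0},\qquad\sum_V\hat q\le\sqrt T .
\end{equation}
Form $W'$ from $W$ by inserting $\one_{\Gamma^c}$ just after $S^{(1)}$ and just before each of the other long runs. We bound $W-W'$ by its first moment and $W'$ by its second moment.

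By \eqref{eq:Gamma} and \eqref{eq:saglam}, applied with $g=G\one/T$, which has $\|g\|_2\le\sqrt n$,
\[
\frac{\langle\one,\hat K_{r_h}\one\rangle}n\le\Big(\frac{\sqrt T}n\Big)^{\alpha_h},\qquad
\frac{\langle\one_\Gamma,\hat K_{r_h}\one\rangle}n\le\frac{2n^{-c_0/2}}{\sqrt T}\Big(\frac{\sqrt T}n\Big)^{\alpha_h}.
\]
The nonnegative matrix $W-W'$ is at most a sum of $\ell$ products, each with one factor $\one_\Gamma$ inserted. Since $\E[Y_h\mid\F]\lesssim1/n$ and $\E[S^{(h)}\mid\F]\lesssim\hat K_{r_h}$,
\[
\E\,\Phi(W-W')\le\E\langle\one,(W-W')\one\rangle\lesssim n\cdot\frac{n^{-c_0/2}}{\sqrt T}\cdot\frac{\sqrt T}n=n^{-c_0/2}.
\]

The function $r\mapsto\|\one_{\Gamma^c}\hat K_{r+T}\|_\HS^2$ is log-convex by the spectral theorem. By Lemma \ref{lm:one}(a), it is at most $3T^{-1/2}\|\one_{\Gamma^c}\hat K_r\one\|_2^2$. Interpolating between $r=0$ and $r=t_1$, and using \eqref{eq:Gamma}, \eqref{eq:q} and Lemma \ref{lm:decay}, we get
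\[
\frac{\|\one_{\Gamma^c}\hat K_{r_h}\|_\HS^2}n\lesssim\chi_h:=\frac{(Tn^{-2-c_0})^{\alpha_h}}{\sqrt T},\qquad
\frac{\|\hat K_{r_h}\one\|_2^2}n\le\beta_h:=n^{-(1+c_0)\alpha_h}.
\]
Let $\mm_h$ and $\ee_h$ be the values of $\mm$ and $\ee$ on the segment of $W'$ that ends with the $h$-th long run, including the inserted projections. By \eqref{eq:run} and Lemma \ref{lm:cross}(a),
\[
\mm_1\lesssim n\beta_1,\qquad\ee_1\lesssim n^2\chi_1,\qquad\mm_h\lesssim\beta_h\mm_{h-1},\qquad\ee_h\lesssim\beta_h\mm_{h-1}+\chi_h\ee_{h-1}.
\]
Since $\chi_h\le\beta_h$ and $\ell\ge2$, we conclude that
\[
\ee(W')\lesssim n\prod_h\beta_h+n^2\prod_h\chi_h=n^{-c_0}\big(1+T^{1-\ell/2}\big)\le2n^{-c_0}.
\]
This proves \eqref{eq:goal}, and with it Proposition \ref{prop:upper}.
\end{proof}

\section{Proof of Theorem \ref{thm:examples}}
\subsection{Proof of Theorem \ref{thm:examples}(a)}
Let $t_2$ solve $n\|\tilde P_{t_2}\|_\HS^2=1$. Since $\Psi(t)\le n\|\tilde P_t\|_\HS^2$, we have $t_*\le t_2$. Some branch has $n^{1-o(1)}$ vertices, so $T\ge n^{1-o(1)}$. By \eqref{eq:HS}, $n\|\tilde P_{t_*}\|_\HS^2\le n^{o(1)}$ and $t_*\ge cT\log n$. Hence $t_2\le t_*+o(T\log n)=(1+o(1))t_*$.\qed

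\subsection{Proof of Theorem \ref{thm:examples}(b)}
Take $o$ to be the root of the tree, and put $T_0=n/(d-1)$. By Theorem \ref{thm:main}, it suffices to show that $t_*\sim\frac12T_0\log(nd)$. Let $m_i=(d^i-1)/(d-1)$, so that a branch $B$ has $m_h$ vertices. Then
\[
T\le\max_x\E_x\tau=\sum_{i=1}^hm_i\le T_0,\qquad
T\ge\frac{\langle\one_B,G\one_B\rangle}{m_h}=\sum_{i=1}^h\frac{d^{h-i}m_i^2}{m_h}\ge\frac{n-1-2h}{d-1}.
\]
So $T\sim T_0$. The differences of the ground states of the $d$ branches are eigenvectors of $L$; they are among the pseudo anti-symmetric eigenvectors of \cite{NN}. Thus $\gamma=1/T$, with multiplicity at least $d-1$.

There are at most $2d^l$ vertices of depth at most $l$, and from any start the walk hits this set in expected time at most $d^{-l}T_0$. By interlacing, at most $2d^l$ eigenvalues of $L$ are smaller than $d^l/T_0$. For $t\ge T_0$, this gives
\[
\Psi(t)\le n\sum_{l\ge0}2d^{l+1}e^{-2d^lt/T_0}\le Cnd\,e^{-2t/T_0},
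\]
which is the upper bound on $t_*$.

For the lower bound, \eqref{eq:R} and Lemma \ref{lm:one}(c) give $Tp_T(x,x)\le\int_0^Tp_u(x,x)\,du\le h+4$. Hence $\max|\tilde p_t|\le ChT^{-1}e^{-t/T}$ for $t\ge T$. At $t=\frac{1-\ep}2T\log(nd)$, we obtain
\[
\Psi(t)\ge\frac{(d-1)e^{-2t/T}}{\max|\tilde p_t|+1/n}\ge c\min\Big(\frac nhe^{-t/T},\,nd\,e^{-2t/T}\Big)\ge\frac{c\,(nd)^{\ep/2}}h .
\]
This tends to infinity, because $h\le\log_2n$.\qed

\end{document}
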